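\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{inthm}{Theorem}
\renewcommand{\theinthm}{\Alph{inthm}}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Hh}{\mathbb H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\dk}{\mathfrak d}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diam}{\operatorname{diam}}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.8em}

\begin{document}
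\title[Near-critical flow lines in the sine-Gordon direction]{Near-critical flow lines in the
sine-Gordon direction: The threshold for absolute continuity with respect to SLE$_\kappa$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Makarov and Smirnov asked whether, for $\kappa\le4$, every massive perturbation of $\SLE_\kappa$ is
mutually absolutely continuous with respect to $\SLE_\kappa$. This has been confirmed in several
cases, most recently for the Ising interface in the thermal direction. We show that the general
answer is negative for every $\kappa\in(0,4]$, and we locate the transition. More precisely, we view
$\SLE_\kappa$ as a flow line of the Gaussian free field and perturb the field by the sine-Gordon
interaction, with $\beta^2<6\pi$ and an arbitrary coupling constant. As the cutoff is removed, the
laws of the curve are tight, and their limits look like $\SLE_\kappa$ at small scales. If
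$\beta^2<(6-\kappa/4)\pi$, the limit is unique, and its density with respect to $\SLE_\kappa$ has
moments of all positive and negative orders. If $\beta^2>(6-\kappa/4)\pi$ and
$\beta^2\ne2\pi\kappa$, every subsequential limit is singular with respect to $\SLE_\kappa$. The
transition takes place where the dimension of the curve is twice the renormalization exponent of the
perturbation.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Background and motivation}
The sine-Gordon model is obtained from the planar Gaussian free field (GFF) by adding the integral
of $\cos(\beta\varphi)$ to its action. It is a basic example of a conformal field theory driven away
from criticality. The cosine has scaling dimension $x=\beta^2/4\pi$, so that its strength at length
$r$ is $r^{2-x}$; it is a relevant perturbation when $\beta^2<8\pi$. For $\beta^2<4\pi$, the field
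in a bounded region is absolutely continuous with respect to the GFF \cite{Fro76}. For
$4\pi\le\beta^2<6\pi$, it can still be constructed \cite{BK87,BB21,BW24}, but it is then singular
\cite{GM24}. At $\beta^2=4\pi$, it is the bosonization of two near-critical Ising models
\cite{PVW25}.

At criticality, interfaces are described by the Schramm--Loewner evolution \cite{Sch00}. For
$\kappa\le4$, $\SLE_\kappa$ is a simple curve of dimension $\dk:=1+\kappa/8$ \cite{Bef08}. Each of
these curves is carried by the GFF: $\SLE_4$ is a level line \cite{SS13}, and the others are flow
lines \cite{Dub09,She16,MS16}. A perturbation of the field therefore perturbs $\SLE_\kappa$ for all
these values of $\kappa$ at once.

The study of off-critical interfaces as ``massive'' versions of $\SLE$ was proposed by Makarov and
Smirnov \cite{MS10}; see also \cite{BBC09}. Their Question~4.5 asks whether, when $\kappa\le4$, the
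massive and the critical curves have equivalent laws for every perturbation. To our knowledge, the
answer has been positive in all the examples treated so far. These include the massive loop-erased
random walk \cite{MS10,CW21} and near-critical dimers \cite{BHS22} for $\kappa=2$, the massive
harmonic explorer and the level line of the massive GFF \cite{Pap23a,Pap23b} for $\kappa=4$, and the
Ising interface in a magnetic field \cite{Pap24} for $\kappa=3$. Feng \cite{Fen26} recently added
the Ising interface in the thermal direction. This example is more delicate, because the whole
near-critical FK-Ising configuration is singular, as Garban and Kupiainen showed \cite{GK25}.

Singular curves are known on the other side of $\kappa=4$. Nolin and Werner \cite{NW09} detected the
perturbation of percolation by adding up many small biases along the interface. Garban and Kupiainen
used the same heuristic to conjecture that the near-critical FK-Ising interface, whose convergence
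is the subject of \cite{OAI26}, is not singular \cite[Conj.~2]{GK25}. This leaves the following
question. Is a simple curve always too thin to reveal a relevant perturbation, and, if not, what
decides whether it does?

In this paper, we answer this question for the sine-Gordon family, in which the dimension $x$ of the
perturbation and the dimension $\dk$ of the curve vary independently. The massive curve is
equivalent to $\SLE_\kappa$ when $\dk<2(2-x)$. It is singular when $\dk>2(2-x)$, apart from at most
one resonant value of $x$ that we do not treat (Theorem~\ref{thm:main}). Both regimes occur for every
$\kappa\in(0,4]$. Thus, for relevant perturbations of the underlying field theory, the answer to
\cite[Question~4.5]{MS10} is negative for every such $\kappa$.

\subsection{The model, the flow line and the space of curves}
Fix $\kappa\in(0,4]$ and put $\chi:=2/\sqrt\kappa-\sqrt\kappa/2$. Let $\Omega$ be a bounded Jordan
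domain with Lipschitz boundary and two marked boundary points. Let $g_0:\Omega\to\Hh$ be a conformal
map sending them to $0$ and $\infty$, with a fixed branch of $\arg g_0'$. A continuous \emph{driving
function} $W$ with $W_0=0$ defines conformal maps $g_t:\Omega_t\to\Hh$ through
$\partial_tg_t=2/(g_t-W_t)$. We put
\[
Z_t:=g_t-W_t,\qquad\theta_t:=\arg Z_t,\qquad h_t:=-\tfrac2{\sqrt\kappa}\,\theta_t-\chi\arg g_t',
\]
and we let $(\cF_t)$ be the filtration of $W$. If $W$ is $\sqrt\kappa$ times a Brownian motion, then
$\Omega_t=\Omega\setminus\gamma[0,t]$, where $\gamma$ is chordal $\SLE_\kappa$. We denote its law by
$\nu$.

\emph{The flow line.} The GFF in a domain has zero boundary values and is extended by zero. Its
covariance is the Green function, normalized so that $G(z,w)\sim-\log|z-w|$. Let $\Pp$ be the
flow-line coupling of $\gamma$ with the field $\varphi=h_0+\mathrm{GFF}$
(Theorem~\ref{in:coupling}). For $\kappa=4$, this is the level-line coupling.

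\emph{The perturbation.} Fix $\beta>0$ with $\beta^2<6\pi$, a coupling constant $\lambda>0$ and a
phase $\omega\in\R$. Put
\[
x:=\beta^2/4\pi\in(0,\tfrac32),\qquad\alpha:=\sqrt{2x};
\]
the frequency $\alpha$ is the usual parameter $\beta$ written in our normalization of the GFF. Let
$m$ be a smooth radial probability density supported in the unit disk, let
$m_\eps:=\eps^{-2}m(\cdot/\eps)$ and let $\varphi_\eps:=m_\eps*\varphi$. The sine-Gordon measure with
cutoff $\eps$ is
\[
d\Q_\eps:=\frac{e^{V(\varphi_\eps)}}{\E[e^{V(\varphi_\eps)}]}\,d\Pp,\qquad
V(\Phi):=\lambda\eps^{-x}\int_\Omega\cos(\alpha\Phi(z)+\omega)\,dz .
\]
Let $\mu_\eps$ be the law of $\gamma$ under $\Q_\eps$, and let $R_\eps:=d\mu_\eps/d\nu$.

\emph{The space of curves.} Curves are compared in the uniform distance, up to reparametrization.
All the curves below determine their driving functions and are determined by them, so we use the
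same symbol for the law of a curve and for that of its driving function.

\subsection{The threshold for absolute continuity with respect to
\texorpdfstring{$\SLE_\kappa$}{SLE}}
Define $\beta_\kappa>0$ and $x_\kappa$ by
\[
\beta_\kappa^2:=\Bigl(6-\frac\kappa4\Bigr)\pi\in[5\pi,6\pi),\qquad
x_\kappa:=\frac{\beta_\kappa^2}{4\pi}=2-\frac\dk2 .
\]

\begin{theorem}\label{thm:main}
Let $\kappa\in(0,4]$, $0<\beta^2<6\pi$, $\lambda>0$ and $\omega\in\R$.
\begin{enumerate}
\item The laws $\mu_\eps$ are tight as $\eps\to0$. Every subsequential limit $\mu$ is the law of a
curve with a continuous driving function. For each $t\ge0$, the process
$(y^{-1}(W_{t+y^2s}-W_t))_{s\ge0}$ converges in law under $\mu$, as $y\to0$, to $\sqrt\kappa$ times
a Brownian motion.
\item If $\beta<\beta_\kappa$, then $R_\eps$ and $R_\eps^{-1}$ converge in $L^p(\nu)$ for every
$p<\infty$. In particular, $\mu_\eps$ converges in total variation, and its limit is mutually
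absolutely continuous with respect to $\nu$.
\item If $\beta>\beta_\kappa$ and $\beta^2\ne2\pi\kappa$, then every subsequential limit $\mu$ is
singular with respect to $\nu$.
\end{enumerate}
\end{theorem}

For example, the level line of the sine-Gordon field is equivalent to $\SLE_4$ for $\beta^2<5\pi$
and singular for $5\pi<\beta^2<6\pi$. By part~(i), the singularity is not caused by a degeneration of
the curve or by a change of $\kappa$. The condition $\beta^2\ne2\pi\kappa$ is automatic in
part~(iii) unless $\frac83<\kappa<3$. Part~(ii) includes the window
$4\pi\le\beta^2<\beta_\kappa^2$, in which the curve has a density although the interaction
$V(\varphi_\eps)$ has divergent variance. The drift of the limiting driving function in part~(ii) is
given in \S\ref{ss:proof}.

\subsection{Organization of the rest of the paper and discussion of the mechanism}
Section~\ref{sec:prelim} contains the notation and the inputs. In Section~\ref{sec:red}, we reduce
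Theorem~\ref{thm:main} to four estimates (E1)--(E4), which are proved in
Sections~\ref{sec:geom}--\ref{sec:bias}, in this order. We now describe the argument.

\emph{The drift.} Under $\Q_\eps$, the drift of $W$ is the integral, against the Poisson kernel at
the tip, of the one-point function of $\sin(\alpha\varphi+\omega)$ in the slit domain. At distance
$r$ from the curve, this function is $O(r^{-x})$, however rough the curve is. We prove this by
adapting the expansion of Brydges and Kennedy \cite{BK87}, in the form used in \cite{BB21,BW24}, to
arbitrary simply connected domains.

\emph{Counting the moves of the curve.} The curve makes about $r^{-\dk}$ moves of diameter $r$, and
each is biased by about $r^{2-x}$. The scale $r$ should therefore contribute $r^{2(2-x)-\dk}$ to the
relative entropy. The upper bound is a deterministic consequence of Hadamard's formula, which plays a
similar role in \cite{MS10,CW21}. As in \cite{Fen26}, the density is then controlled by the
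exponential moments of a \emph{proximity functional} of the curve. Ours has a power-law singularity,
and we need it up to the optimal exponent.

\emph{Excluding cancellations.} For the lower bound, we add up biases, following the idea of
\cite{NW09}. Here the drift is an oscillating integral, and no monotonicity fixes its sign. We show
that it cannot vanish for all local shapes of the curve unless $\beta^2=2\pi\kappa$. We then show
that a positive fraction of the moves end in a shape for which the local part of the drift is
nonzero and dominates the rest.

\subsection{Outlook}
We list what the theorem leaves open.

\emph{The threshold itself, and uniqueness.} We do not decide the case $\beta=\beta_\kappa$, where we
expect singularity. We also do not prove that the limit is unique for $\beta\ge\beta_\kappa$.

\emph{The resonance.} The exception in part~(iii) reflects an exact cancellation. If
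$\beta^2=2\pi\kappa$, the integrand in \eqref{eq:I} is $(\im w)^{1-x}$ times a holomorphic function,
and the leading term of the drift vanishes by Cauchy's theorem. At this value, the physics literature
relates the sine-Gordon model to the $\Phi_{1,3}$ perturbation of a minimal model \cite{Smi90}. For
$\kappa=3$, this is the thermal perturbation of the Ising model studied in \cite{Fen26}, and
$\beta^2=6\pi$ is the endpoint of our range. We expect absolute continuity at the resonance for all
$\kappa<3$; Theorem~\ref{thm:main}(ii) proves it for $\kappa<\frac83$.

\emph{Lattice models.} Our cutoff is a mollification, and we prove no convergence statement for a
lattice interface. The comparison of $\dk$ with $2(2-x)$ does agree with the lattice results of
\cite{NW09}, where $(\dk,x)=(\frac74,\frac54)$, and of \cite{Fen26}, where
$(\dk,x)=(\frac{11}8,1)$.

\section{Preliminaries}\label{sec:prelim}
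In this section, we fix the notation and state the results that we use. Constants $c,C$, and those
implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, may depend on
$\Omega,g_0,\kappa,\beta,\lambda$ and $m$. They never depend on $\eps$, which is always small. Sums
over a scale $u$ run over the powers of $2$ up to $2\diam\Omega$. We write $(f,g):=\int fg$, and
$\mu[X]$ for the integral of $X$ against a measure $\mu$.

\subsection{Loewner toolbox}
Let $G_t$ be the Green function of $\Omega_t$. Let $d_t(z)$ be the distance from $z$ to the
complement of $\Omega_t$, and $\rho_t(z)$ the conformal radius, so that $d_t\le\rho_t\le4d_t$. We put
\[
f_t:=Z_t^{-1},\qquad Y_t:=\im Z_t,\qquad p_t:=Y_t/|Z_t|^2 .
\]
The distortion theorem gives $|\nabla h_t|\lesssim1/d_t$. The Loewner equation and, for the last
identity, It\^o's formula under $\nu$ give
\begin{equation}\label{eq:loewner}
\partial_tY_t=-2p_t,\quad\partial_t\log\rho_t=-4p_t^2,\quad
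\partial_tG_t(z,w)=-4p_t(z)p_t(w),\quad dh_t=-\tfrac2{\sqrt\kappa}\,p_t\,dW_t .
\end{equation}
The third identity is Hadamard's formula. We call $\log(\rho_0(z)/\rho_t(z))$ the \emph{radial time}
of $z$. Under $\nu$, the martingale part of $d\theta_t$ is $p_t\,dW_t$. In radial time,
$\theta_t(z)$ is a diffusion with generator
\[
\mathcal L:=\tfrac\kappa8\,\partial_\theta^2-\bigl(1-\tfrac\kappa4\bigr)\cot\theta\,\partial_\theta ,
\]
killed at $\{0,\pi\}$. Its lifetime is $T:=\log(\rho_0(z)/\rho_\infty(z))$.

\subsection{Inputs}
\begin{inthm}[flow-line coupling; \cite{Dub09}, {\cite[Thm.~1.1]{She16}},
{\cite[Thm.~1.1]{MS16}}]\label{in:coupling}
There is a coupling $\Pp$ of $\gamma\sim\nu$ with $\varphi=h_0+\mathrm{GFF}$ in which, for every
finite stopping time $\tau$, the conditional law of $\varphi$ given $\cF_\tau$ is that of $h_\tau$
plus a GFF in $\Omega_\tau$.
\end{inthm}

\begin{inthm}[size of the curve; \cite{Bef08,LW13} and {\cite[Thm.~1.1]{LR15}}]\label{in:size}
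Uniformly in the initial angle, $\nu(T>s)\lesssim e^{-(2-\dk)s}$. Almost surely, the
$\dk$-dimensional Minkowski content of $g_0(\gamma[1,2])$ exists and is positive.
\end{inthm}

A quadrilateral in $\Omega_\tau$ is \emph{avoidable} if two opposite sides lie on
$\partial\Omega_\tau$ and it does not separate the tip from the target. A crossing joins the other
two sides.

\begin{inthm}[{\cite[Thm.~1.5, Cor.~1.7 and Prop.~2.6]{KS17}}]\label{in:KS}
Consider a family of laws of simple curves in $\Omega$ between the marked points. Suppose that there
is $M$ such that, for each law and each stopping time $\tau$, every avoidable quadrilateral of
modulus at least $M$ is crossed after $\tau$ with conditional probability at most $\frac12$. Then the
family is tight. Along a convergent sequence, the limiting curve has a continuous driving function,
and the driving functions converge to it in law, locally uniformly.
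\end{inthm}

\subsection{Brownian estimates}
Let $U\subseteq\Omega$ be simply connected, with Green function $G$, boundary distance $d$ and
conformal radius $\rho$. For a Brownian motion $B$ started at $z$ and killed on leaving $U$, put
\[
\Theta(z;A):=\mathbf E_z\bigl[\sup\{\rho(B_s)^{2-x}:B_s\in A\}\bigr],\qquad\Theta(z):=\Theta(z;U),
\]
with $\sup\emptyset=0$. These quantities increase with $U$. We write $\Theta_t$ when $U=\Omega_t$.

\begin{lemma}\label{lem:BM}
The following hold uniformly in $U$ and $z\in U$.
\begin{enumerate}
\item $\int_{\{d\le u\}}G(z,w)\,dw\lesssim u^2$ for every $u>0$.
\item $\int_AG(z,w)d(w)^{-x}dw\lesssim\Theta(z;A)$, and $\Theta(z)\lesssim d(z)^{1/2}$.
\item $\Theta(z)\lesssim v^{2-x}+\int_{\{d\ge v\}}G(z,w)d(w)^{-x}dw$ for every $v\ge d(z)$.
\item $\Theta(z')\le C(L)\Theta(z)$ if $z'$ is within hyperbolic distance $L$ of $z$.
\end{enumerate}
\end{lemma}
\begin{proof}
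From a point with $d\le u$, the motion is killed within time $u^2$ with probability at least $c$.
This gives (i). By (i) and the Markov property, the integral of $Gd^{-x}$ over
$A\cap\{u/2<d\le u\}$ is at most $Cu^{2-x}$ times the probability of hitting this set. Summing over
$u$ gives the first bound in (ii). The second follows from Beurling's estimate, since
$2-x>\frac12$. A motion that hits $\{d=u\}$ spends an expected time at least $cu^2$ in
$\{u/2\le d\le2u\}$, and summing over $u\ge2v$ gives (iii). For (iv), stop both motions on the
hyperbolic circle of radius $L+1$ around $z$ and use Harnack's inequality; inside this circle,
$\rho^{2-x}\le C(L)\Theta(z)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} modulo four estimates}\label{sec:red}
In this section, we compute the density $R_\eps$, state the four estimates and deduce the theorem
from them.

\subsection{The density and the drift}
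The derivative of $V$ at $\varphi_\eps$ is the function
$J:=-\lambda\alpha\eps^{-x}\sin(\alpha\varphi_\eps+\omega)\mathbf 1_\Omega$. We put
\[
j^\eps_t(z):=\Q_\eps[(m_\eps*J)(z)\mid\cF_t],\qquad
b^\eps_t:=-\tfrac2{\sqrt\kappa}\,(j^\eps_t,p_t).
\]
For each $z$, the process $j^\eps_t(z)$ is a bounded $\Q_\eps$-martingale.

\begin{lemma}\label{lem:girsanov}
We have $R_\eps=\exp\bigl(\int_0^\infty b^\eps_t\,dW_t-\frac\kappa2\int_0^\infty(b^\eps_t)^2dt\bigr)$.
Under $\Q_\eps$, the process $W_t-\kappa\int_0^tb^\eps_s\,ds$ is $\sqrt\kappa$ times a Brownian
motion.
\end{lemma}
\begin{proof}
For bounded $f$, Theorem~\ref{in:coupling} gives
$N_t:=\E[e^{i(\varphi,f)}\mid\cF_t]=\exp(i(h_t,f)-\frac12(f,G_tf))$. By \eqref{eq:loewner},
$dN_t=-\frac{2i}{\sqrt\kappa}N_t\,(p_t,f)\,dW_t$. The exponential series writes
$e^{V(\varphi_\eps)}$ as an absolutely convergent mixture of variables $e^{i(\varphi,f)}$. Hence the
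martingale $\E[e^{V(\varphi_\eps)}\mid\cF_t]$, which is bounded above and away from $0$, has
differential $\E[e^{V(\varphi_\eps)}\mid\cF_t]\,b^\eps_t\,dW_t$. Both claims follow, the second by
Girsanov's theorem.
\end{proof}

\subsection{The reduction to four estimates}
For $0<q<2-\dk$, the \emph{proximity functional} of the curve is
\[
\Pi_q:=\int_\Omega\rho_\infty(z)^{-q}\,dz .
\]
A \emph{test} consists of deterministic times $t_1<t_2<\cdots$, of $\cF_{t_k}$-measurable signs
$\varsigma_k\in\{0,\pm1\}$ and of $\cF_{t_{k+1}}$-measurable variables $X_k\in[-1,1]$ with
$\nu[X_k\mid\cF_{t_k}]=0$. Its \emph{size} is $N:=\sum_k|\varsigma_k|$. We will prove the following.
\begin{enumerate}[label=\textup{(E\arabic*)}]
\item If $\max(0,2x-2)<q<2-\dk$, then $\int_0^\infty(d_t^{-x},p_t)^2dt\le C(q)\Pi_q$, and
$\nu[e^{a\Pi_q}]<\infty$ for every $a$ (Proposition~\ref{prop:E1}).
\item We have $|j^\eps_t|\lesssim d_t^{-x}$. For each $t$, $\nu$-almost surely, $j_t^\eps$ converges
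as $\eps\to0$, as a distribution on $\Omega_t$, to a function $j_t$ (Proposition~\ref{prop:E2}).
\item The laws $\mu_\eps$ satisfy the hypothesis of Theorem~\ref{in:KS}, and their limits have the
small-scale behavior stated in Theorem~\ref{thm:main}(i) (Proposition~\ref{prop:E3}).
\item Let $x>x_\kappa$ and $x\ne\kappa/2$. Let $\mu$ be a subsequential limit, and let
$\zeta\le\nu$ be a nonzero measure. There is $c>0$ such that, for every small $r$, some test
satisfies
\[
N\le r^{-\dk},\qquad\zeta[N]\ge\frac{c\,r^{-\dk}}{\log(1/r)},\qquad
\varsigma_k\,\mu[X_k\mid\cF_{t_k}]\ge c\,r^{2-x}|\varsigma_k|\quad\text{for all }k
\]
(\S\ref{ss:E4}).
\end{enumerate}

\subsection{The three conclusions, assuming the four estimates}\label{ss:proof}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (i) follows from (E3) and Theorem~\ref{in:KS}.

\emph{Absolute continuity.} The condition $x<x_\kappa$ is equivalent to $2x-2<2-\dk$, so (E1)
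applies for some $q$. By (E2), $|b^\eps_t|\lesssim(d_t^{-x},p_t)$. By dominated convergence,
$b^\eps_t$ converges in $L^2(\nu\otimes dt)$ to $b_t:=-\frac2{\sqrt\kappa}(j_t,p_t)$. Hence
$\log R_\eps$ converges in probability. Moreover, for every real $p$, the Cauchy--Schwarz inequality
and Lemma~\ref{lem:girsanov} give
\[
\nu[R_\eps^{\,p}]^2\le\nu\Bigl[\exp\Bigl((2p^2-p)\kappa\int_0^\infty(b^\eps_t)^2dt\Bigr)\Bigr]
\le\nu\bigl[e^{C(p,q)\Pi_q}\bigr]<\infty .
\]
Part (ii) follows by uniform integrability. Under the limiting law, $W$ has drift $\kappa b_t$.

\emph{Singularity.} Suppose that $\zeta:=\mu\wedge\nu$ is nonzero, and take the test given by (E4).
Put $S:=\sum_k\varsigma_kX_k$ and $\bar S:=\sum_k\varsigma_k\,\mu[X_k\mid\cF_{t_k}]$. By the
orthogonality of martingale increments, $\nu[S^2]\le r^{-\dk}$ and
$\mu[(S-\bar S)^2]\le r^{-\dk}$. Since $\zeta$ is dominated by both measures,
\[
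\frac{c^2\,r^{2-x-\dk}}{\log(1/r)}\le\zeta[\bar S]\le\nu[|S|]+\mu[|S-\bar S|]\le2r^{-\dk/2}.
\]
This is false for small $r$, because $x>2-\dk/2$.
\end{proof}

\section{Exponential moments of the proximity functional: Proof of (E1)}\label{sec:geom}
In this section, we bound the energy of the drift by the proximity functional, one scale at a time.
The same bound then controls the fluctuations of the proximity functional itself.

\begin{lemma}[energy of one scale]\label{lem:energy}
For every $u>0$ and every simple curve,
\[
\int_0^\infty\Bigl(\int_{\{d_t\le u\}}p_t(z)\,dz\Bigr)^2dt\lesssim
u^2\,\bigl|\{z\in\Omega:d_\infty(z)\le u\}\bigr| .
\]
\end{lemma}
\begin{proof}
Let $\tau(z):=\inf\{t:d_t(z)\le u\}$. We expand the square and use the symmetry in the two
variables. By Hadamard's formula, the left-hand side is at most
\[
2\iint_{\tau(w)\le\tau(z)<\infty}\int_{\tau(z)}^\infty p_t(z)p_t(w)\,dt\,dw\,dz
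\le\frac12\int_{\tau(z)<\infty}\int_{\{d_{\tau(z)}\le u\}}G_{\tau(z)}(z,w)\,dw\,dz .
\]
The inner integral is $O(u^2)$ by Lemma~\ref{lem:BM}(i).
\end{proof}

\begin{proposition}\label{prop:E1}
Estimate \textup{(E1)} holds. Moreover, $\nu[\Pi_q]<\infty$ for every $0<q<2-\dk$.
\end{proposition}
\begin{proof}
For $a>0$, we have $d_t^{-a}\lesssim\sum_uu^{-a}\mathbf 1\{d_t\le u\}$. Minkowski's inequality and
Lemma~\ref{lem:energy} give
\begin{equation}\label{eq:energy}
\Bigl(\int_0^\infty(d_t^{-a},p_t)^2dt\Bigr)^{1/2}\lesssim
\sum_uu^{1-a}\,\bigl|\{z\in\Omega:d_\infty(z)\le u\}\bigr|^{1/2}.
\end{equation}
The area on the right is at most $(4u)^q\Pi_q$. Taking $a=x$ proves the first claim of (E1).

Now let $0<q<2-\dk$. By Theorem~\ref{in:size}, the expectation $k(\theta)$ of $e^{qT}$ for the
diffusion started at $\theta$ is bounded. It is symmetric about $\pi/2$ and solves
$\mathcal Lk=-qk$. With $w:=\sin^{2-8/\kappa}\theta$, this equation reads
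$(wk')'=-(8q/\kappa)wk$. Since $\kappa\le4$, the function $w$ is nonincreasing on $(0,\pi/2]$.
Integrating from $\theta$ to $\pi/2$ therefore shows that $k'$ is bounded.

The martingale $\nu[\rho_\infty(z)^{-q}\mid\cF_t]$ equals $\rho_t(z)^{-q}k(\theta_t(z))$.
Integrating it over $z$, we obtain
\[
\Pi_q=\int_\Omega\rho_0^{-q}k(\theta_0)+\int_0^\infty\bigl(\rho_t^{-q}k'(\theta_t),p_t\bigr)\,dW_t .
\]
The first term is $\nu[\Pi_q]$, and it is finite because $q<1$ and $\Omega$ is Lipschitz. The
stochastic Fubini theorem applies because
$(\int\rho_t^{-2q}p_t^2\,dt)^{1/2}\lesssim\rho_\infty^{-q}$ by \eqref{eq:loewner}. By
\eqref{eq:energy} with $a=q<1$, the quadratic variation of the stochastic integral is bounded by a
deterministic constant. Hence $\Pi_q$ has Gaussian tails.
\end{proof}

\section{The sine-Gordon field in the slit domain: Proof of (E2)}\label{sec:field}
In this section, $U\subseteq\Omega$ is an arbitrary simply connected domain, with $G,d,\rho$ as in
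Lemma~\ref{lem:BM}. We fix $h\in L^1(\Omega)$, harmonic in $U$, with $|\nabla h|\lesssim1/d$. Let
$\langle\cdot\rangle$ be the expectation for $\varphi=h+\mathrm{GFF}_U$, weighted by
$e^{V(\varphi_\eps)}$, and let $j:=\langle m_\eps*J\rangle$. By Theorem~\ref{in:coupling}, the choice
$(U,h)=(\Omega_\tau,h_\tau)$ gives $\Q_\eps[\,\cdot\mid\cF_\tau]$ and $j=j^\eps_\tau$. We put
\[
\|g\|_*:=\int_Ud^{-x}\bigl(|g|+d\,|\nabla g|\bigr).
\]

\begin{proposition}\label{prop:E2}
There are $A,\eta_0>0$ such that the following hold, uniformly in $U$ and $h$.
\begin{enumerate}
\item $|j|\lesssim d^{-x}$ in $U$. Where $d\ge5\eps$,
\[
j=-A\rho^{-x}\bigl[\sin(\alpha h+\omega)+O(d^{\eta_0}+\eps/d)\bigr].
\]
\item For bounded $f$, we have
$\log\langle e^{(\varphi-h,f)}\rangle=\frac12(f,Gf)+O(\|Gf\|_*)$.
\end{enumerate}
Moreover, if $\int_\Omega d^{-q}<\infty$ for some $q>0$, then $j$ converges as a distribution on $U$
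as $\eps\to0$.
\end{proposition}
The last hypothesis holds almost surely for $\Omega_t$, since $\nu[\Pi_q]<\infty$. Thus
Proposition~\ref{prop:E2} implies (E2).

\subsection{Decomposition of the covariance}
Let $P_r:=(1-r^2\Delta)^{-1}$, with Dirichlet boundary condition in $U$. Kernels are extended by
zero. We have
\[
G=2\pi r^2(P_r+P_r^2+P_r^3)+GP_r^3=\int_0^r12\pi u^2P_u^4\,\frac{du}u+GP_r^3 .
\]
Let $K_u$ be the kernel $12\pi u^2P_u^4$, convolved with $m_\eps$ in both variables, and let
$C_r:=\int_0^rK_u\,du/u$. These kernels are smooth, nonnegative and positive semidefinite. For
$r\le1$, put
\[
\bar r:=r\vee\eps,\qquad\ell_r:=(d\wedge r)\vee\eps,\qquad e_r:=(\ell_r/\bar r)^{\eta_0},\qquad
E_r(z,w):=(1+|z-w|/\bar r)^2 .
\]
For a function $g$, we write $[g]_r:=|g|+\ell_r|\nabla g|$. For a kernel, we write
$[K]_r:=\sum_{a,b\in\{0,1\}}\ell_r(z)^a\ell_r(w)^b|\nabla_z^a\nabla_w^bK|$.

\begin{lemma}\label{lem:kernels}
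If $\eta_0\in(0,x\wedge\frac14]$ is small enough, then:
\begin{enumerate}
\item $C_r(z,z)=\log(\ell_r(z)/\eps)+O(1)$ and
$C_r(z,w)\le\log_+\bigl(\ell_r(z)/(|z-w|\vee\eps)\bigr)+C$;
\item $[K_r]_r\lesssim1$ and
$\int([K_r]_r+C_r)(z,w)\,\ell_r(w)^{-x}E_r(z,w)\,dw\lesssim r^{2-x}e_r(z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $P:=P_r$ and $l:=d\wedge r$. The kernel $2\pi r^2P$ is the Green function with mass $1/r$. It
is at most $G$, at most its full-plane counterpart and at least its counterpart in $B(z,l(z))$. Hence
it equals $\log_+(l(z)/|z-w|)+O(1)$ and decays exponentially at scale $r$. The kernels $r^2P^2$ and
$r^2P^3$ are bounded. This gives (i).

If $r\le\eps$, then $\ell_r=\eps$ and $e_r=1$, and (ii) follows by putting the derivatives on the
mollifiers. Let $r>\eps$. Lemma~\ref{lem:BM}(i) gives $P(l^{-7/4})\lesssim r^{-7/4}$, and Beurling's
estimate gives $P1\lesssim(l/r)^{1/4}$. By H\"older's inequality and the exponential decay,
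\begin{equation}\label{eq:kato}
\int_UP(z,w)\,l(w)^{-x}E_r(z,w)\,dw\lesssim r^{-x}(l(z)/r)^{\eta_0}.
\end{equation}
Let $\widetilde P:=P+l(z)|\nabla_zP|+l(w)|\nabla_wP|$. By the gradient estimate for positive
solutions, $\widetilde P\lesssim(1+l(z)/|z-w|)P$. Thus $\widetilde P1\lesssim1$. Moreover,
$\widetilde P$ satisfies \eqref{eq:kato}, because the region $|z-w|\le l(z)/2$ contributes
$O(r^{-2}l(z)^{2-x})$. Since $r^{-x}\le l^{-x}$ and $E_r(z,w)\le E_r(z,z')E_r(z',w)$, the first four
powers of $\widetilde P$ satisfy \eqref{eq:kato} as well. Finally, for $g$ vanishing outside $U$,
\begin{equation}\label{eq:mollify}
[m_\eps*g]_r(z)\lesssim\eps^{-2}\int_{B(z,\eps)\cap U}\bigl(|g|+l\,|\nabla g|\bigr).
\end{equation}
Indeed, we put the derivative on $m_\eps$ if $\ell_r(z)\le4\eps$, and on $g$ otherwise. We apply
\eqref{eq:mollify} in both variables. Since $\ell_r\ge l$ and $\ell_r$ changes by a bounded factor on
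disks of radius $\eps$, this proves (ii).
\end{proof}

\subsection{The expansion of the effective potential}
Let $V_r(\Phi):=\log\mathbf E\,e^{V(\Phi+\Gamma_r)}$, where $\Gamma_r$ is a centered Gaussian field
with covariance $C_r$. A \emph{charge} is a pair $\xi_i=(z_i,\sigma_i)\in\Omega\times\{\pm1\}$. For
$\xi=(\xi_1,\dots,\xi_n)$, we write $\Phi(\xi):=\sum_i\sigma_i\Phi(z_i)$, and similarly in each
variable of a kernel. The cumulant expansion reads
\begin{equation}\label{eq:series}
V_r(\Phi)=\sum_{n\ge1}\frac1{n!}\int v_{n,r}(\xi)\,e^{i\alpha\Phi(\xi)}\,d\xi,
\end{equation}
where
\[
v_{1,r}(\xi_1)=\tfrac\lambda2\,e^{i\sigma_1\omega}\eps^{-x}e^{-xC_r(z_1,z_1)},\qquad
v_{n,r}(\xi)=\prod_iv_{1,r}(\xi_i)\sum_{\mathcal G}\prod_{ik\in\mathcal G}
\bigl(e^{-2xC_r(\xi_i,\xi_k)}-1\bigr),
\]
and $\mathcal G$ runs over the connected graphs on $\{1,\dots,n\}$. For $n\ge2$, the heat equation
for $e^{V_r}$ gives the recursion of \cite{BK87}:
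\begin{equation}\label{eq:BK}
v_{n,r}(\xi)=-x\int_0^re^{-x(C_r-C_u)(\xi,\xi)}\sum_IK_u(\xi_I,\xi_{I^c})\,
v_{|I|,u}(\xi_I)\,v_{n-|I|,u}(\xi_{I^c})\,\frac{du}u ,
\end{equation}
where $I$ runs over the nonempty proper subsets of $\{1,\dots,n\}$.

For $x\ge1$, the integral of $v_{2,r}$ diverges as $\eps\to0$, and we have to use a cancellation.
Call $\xi$ a \emph{dipole} at scale $r$ if $r>\eps$, $n=2$, $\sigma_1\ne\sigma_2$ and
$|z_1-z_2|\le\frac14\min_i\ell_r(z_i)$. For a dipole, let $\pi_\xi$ be the uniform measure on the
segment $[z_1,z_2]$, with total mass $|z_1-z_2|/\min_i\ell_r(z_i)$. Otherwise, let
$\pi_\xi:=\sum_i\delta_{z_i}$. In all cases,
\begin{equation}\label{eq:dipole}
|\Phi(\xi)|\lesssim\int[\Phi]_r\,d\pi_\xi,\qquad
|K_r(\xi,\xi')|\lesssim\iint[K_r]_r\,d\pi_\xi\,d\pi_{\xi'} .
\end{equation}

\begin{lemma}\label{lem:ursell}
There are $A_0,A_1$ such that, with $N_n(r):=A_0n^{n-2}(A_1r^{2-x})^{n-1}$,
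\begin{align}
\int|v_{n,r}|\,\pi_\xi(\R^2)\,d\xi_2\cdots d\xi_n&\le nN_n(r)\,(\ell_r^{-x}e_r)(z_1)&&(n\ge2),
\label{eq:root}\\
\int|v_{n,r}|\,\pi_\xi(dw)\,d\xi&\le2nN_n(r)\,\ell_r(w)^{-x}\,dw&&(n\ge1).\label{eq:source}
\end{align}
\end{lemma}
\begin{proof}
For $n\ge3$, \eqref{eq:source} follows from \eqref{eq:root} by symmetry. We put
$E_r(\xi):=(1+\diam\xi/\bar r)^2$ and proceed in three steps.

\emph{Step 1: $n\le2$.} By Lemma~\ref{lem:kernels}(i), $|v_{1,r}|\asymp\ell_r^{-x}$. For a pair that
is not a dipole, $|v_{2,r}|\lesssim\ell_r(z_1)^{-x}\ell_r(z_2)^{-x}C_r(z_1,z_2)$, and
Lemma~\ref{lem:kernels}(ii) applies. For a dipole, $|v_{2,r}|\lesssim|z_1-z_2|^{-2x}$. With
$\ell:=\ell_r(z_1)$, the dipoles therefore contribute at most
\[
C\ell^{-1}\int_{|w|\le\ell}|w|^{1-2x}\,dw\lesssim\ell^{2-2x}\le r^{2-x}\ell^{-x}e_r(z_1)
\]
to \eqref{eq:root}; here we use $x<\frac32$. For \eqref{eq:source}, we use the same bound after the
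change of variables $(z_1,z_2)\mapsto(z_1+t(z_2-z_1),z_2-z_1)$, $t\in[0,1]$. These bounds remain
valid with an additional factor $E_r(\xi)$ in the integrands.

\emph{Step 2: $n=3$.} Let $u':=\bar u\vee4\diam\xi$. The total charge is odd, and
$[K_v]_v\lesssim1$. Hence $K_v(\xi,\xi)\ge K_v(z_1,z_1)-C\diam\xi/v$ for $u'<v\le\ell_r(z_1)$. For
the other values of $v$, we use $K_v(\xi,\xi)\ge0$. By Lemma~\ref{lem:kernels}(i),
\[
e^{-x(C_r-C_u)(\xi,\xi)}\lesssim\bigl(1\wedge u'/\ell_r(z_1)\bigr)^x
\lesssim(\ell_u/\ell_r)^x(z_1)\,E_u(\xi).
\]
We have $E_u(\xi)\le E_u(\xi_I)E_u(z,w)E_u(\xi_{I^c})$ for $z$ and $w$ in the supports of
$\pi_{\xi_I}$ and $\pi_{\xi_{I^c}}$. We insert this and \eqref{eq:dipole} in \eqref{eq:BK}. We first
integrate the part that does not contain $\xi_1$, using \eqref{eq:source} and
Lemma~\ref{lem:kernels}(ii), and then the other part, using \eqref{eq:root} if it is a pair. Since
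$e_u\le(r/u)^{\eta_0}e_r$, we obtain
\[
\int|v_{3,r}|\,d\xi_2d\xi_3\lesssim\ell_r(z_1)^{-x}\int_0^re_u(z_1)\,u^{2(2-x)}\frac{du}u
\lesssim r^{2(2-x)}(\ell_r^{-x}e_r)(z_1).
\]

\emph{Step 3: $n\ge4$.} We argue by induction. We bound the exponential in \eqref{eq:BK} by $1$ and
integrate in the same order. Since $\ell_u^{-x}e_u\le(r/u)^x\ell_r^{-x}e_r$,
\[
\frac{\int|v_{n,r}|\,d\xi_2\cdots d\xi_n}{(\ell_r^{-x}e_r)(z_1)}\le
C\sum_{k=1}^{n-1}\binom nkk(n-k)\int_0^rN_k(u)N_{n-k}(u)\,u^{2-x}\Bigl(\frac ru\Bigr)^x\frac{du}u .
\]
By the identity $\sum_k\binom nkk^{k-1}(n-k)^{n-k-1}=2(n-1)n^{n-2}$, the right-hand side equals
\[
\frac{2CA_0}{A_1}\cdot\frac{n-1}{(n-1)(2-x)-x}\cdot N_n(r).
\]
The middle factor is at most $3/(6-4x)$, so the induction closes for $A_1$ large.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:E2}}
Fix $r$ with $2eA_1r^{2-x}\le1$. Then \eqref{eq:series} converges. It represents $V_r$ by analytic
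continuation from small $\lambda$. Let $\psi$ be the centered Gaussian field with covariance
$GP_r^3$, and put
\[
\mathcal V(g):=V_r(m_\eps*(h+g))-V_r(m_\eps*h).
\]
Under $\langle\cdot\rangle$, the law of $\psi$ is its Gaussian law weighted by
$e^{\mathcal V(\psi)}$. By \eqref{eq:dipole}, \eqref{eq:source} and \eqref{eq:mollify},
\begin{equation}\label{eq:lip}
|\mathcal V(g)-\mathcal V(g')|\lesssim\|g-g'\|_* .
\end{equation}

\emph{Step 1: the large scales.} The covariance of $\psi$ is $P_r(GP_r)P_r$, and $GP_r$ has a
bounded kernel. Hence the $L^2$ norm of $|\psi(z)|+d(z)|\nabla\psi(z)|$ is at most
$C\widetilde P1(z)\lesssim d(z)^{\eta_0}$. By \eqref{eq:kato} for the symmetric kernel
$\widetilde P$, we have $\int_Ud^{-x}\,\widetilde P1\lesssim1$. Thus the $L^p$ norm of $\|\psi\|_*$
is $O(\sqrt p)$, and all its exponential moments are uniformly bounded. Since $\mathcal V(0)=0$,
\eqref{eq:lip} shows that the density $e^{\mathcal V(\psi)}/\mathbf E\,e^{\mathcal V(\psi)}$ is
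bounded in $L^2$. Consequently,
\begin{equation}\label{eq:IR}
\bigl\langle[m_\eps*\psi]_r(z)\bigr\rangle\lesssim e_r(z).
\end{equation}
By the Cameron--Martin formula,
\begin{equation}\label{eq:CM}
\langle e^{(\varphi-h,f)}\rangle=e^{(f,Gf)/2}\;
\mathbf E\,e^{\mathcal V(\psi+Gf)}\big/\,\mathbf E\,e^{\mathcal V(\psi)} ,
\end{equation}
and (ii) follows from \eqref{eq:lip}.

\emph{Step 2: the one-point function.} The conditional expectation of $J(z)$ given $\psi$ is the
functional derivative of $V_r$ at $\Phi:=m_\eps*(h+\psi)$, evaluated at $z$. By \eqref{eq:root}, the
terms with $n\ge2$ other than dipoles contribute $O(\ell_r^{-x}e_r)$. The two dipoles at $(z,w)$
have the same real weight, so that together they contribute at most
\[
C\int|v_{2,r}|\;\bigl|\sin\bigl(\alpha(\Phi(z)-\Phi(w))\bigr)\bigr|\,dw .
\]
If $d(z)<4\eps$, then $|v_{2,r}|\lesssim\eps^{-2x}$, and this is $O(\eps^{2-2x})$. Otherwise,
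$\langle|\Phi(z)-\Phi(w)|\rangle\lesssim|z-w|/\ell_r(z)$ by \eqref{eq:IR} and the hypothesis on $h$,
and \eqref{eq:root} applies. In both cases, the expectation is $O(\ell_r^{-x}e_r)$. Using
\eqref{eq:IR} in the term $n=1$, we obtain, for $z\in\Omega$,
\[
\langle J(z)\rangle=-\lambda\alpha\,\eps^{-x}e^{-xC_r(z,z)}\sin\bigl(\alpha\,m_\eps*h(z)+\omega\bigr)
+O\bigl((d(z)\vee\eps)^{\eta_0-x}\bigr).
\]
This is $O((d\vee\eps)^{-x})$. If $d(z)>\eps$, then $m_\eps*h(z)=h(z)$ and
$C_r(z,z)=\log(\rho(z)/\eps)+c_m+O(d(z)^{\eta_0})$, where $c_m$ depends only on $m$. Convolving with
$m_\eps$ gives (i), with $A=\lambda\alpha e^{-xc_m}$.

\emph{Step 3: convergence.} Fix $x'\in(x,\frac32)$, and let $g$ have finite norm $\|g\|_*$ for the
exponent $x'$. By Step~1, this holds almost surely for $g=\psi$. In the $n$-th term of
$\mathcal V(g)$, replace $x$ by a complex parameter in the formula for $v_{n,r}$, keeping $\alpha$
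fixed. The proof of Lemma~\ref{lem:ursell} uses only absolute values, so it applies with the real
part of the parameter. The term is thus holomorphic in the strip
$\{0<\operatorname{Re}<x'\}$ and locally bounded there, uniformly in $\eps$. For a real parameter
$s$, we have
\[
|v_{n,r}|\le C(n)\prod_id(z_i)^{-s}\prod_{i<k}|z_i-z_k|^{-2s}.
\]
If $s$ is small in terms of $n$ and $q$, this bound is integrable, and the term converges as
$\eps\to0$ by dominated convergence. By Vitali's theorem, it converges at the parameter $x$ as well.
The terms are summable uniformly in $\eps$, so $\mathcal V(g)$ converges.

Now let $g\in C_c^\infty(U)$ and $f:=-\Delta g/2\pi$, so that $Gf=g$. By \eqref{eq:lip},
\eqref{eq:CM} and dominated convergence, the Laplace transform of $(\varphi-h,f)$ converges on $\R$.
Hence its mean converges. By Gaussian integration by parts, this mean is $(j,g)$.\qed

\section{Tightness and the small-scale behavior: Proof of (E3)}\label{sec:tight}
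In this section, we show that the driving function is nearly Brownian at small scales, uniformly in
$\eps$. Given a stopping time $\tau$ and an $\cF_\tau$-measurable $y>0$, the \emph{step of size $y$
from $\tau$} is the interval $[\tau,\tau+\sigma]$, where
\[
\sigma:=y^2\wedge\inf\{s:|W_{\tau+s}-W_\tau|=y\}.
\]
Its \emph{center} is $z_*:=f_\tau(4iy)$, and its \emph{radius} is $\rho_\tau(z_*)$. During the step,
$Y(z_*)\asymp|Z(z_*)|\asymp y$. From now on, $\Delta$ denotes the increment over a step, and
$\E_\tau:=\Q_\eps[\,\cdot\mid\cF_\tau]$. The next lemma follows the scheme of \cite{LSW04}.

\begin{lemma}\label{lem:step}
For every $\eta\in(0,\frac12]$, there is $r(\eta)>0$ such that every step of radius at most
$r(\eta)$ satisfies
\[
|\E_\tau[\Delta W]|\le\eta y,\qquad|\E_\tau[(\Delta W)^2-\kappa\sigma]|\le\eta y^2,\qquad
\E_\tau[\sigma]\ge y^2/10 .
\]
\end{lemma}
\begin{proof}
Let $M$ be large and $z:=f_\tau(iMy)$. By the Loewner equation,
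\[
\Delta h(z)=-\frac2{\sqrt\kappa}\,\frac{\Delta W}{My}+O(M^{-3}),\qquad
\Delta\log\rho(z)=-\frac{4\sigma}{(My)^2}+O(M^{-3}).
\]
Let $v:=d_\tau(z)/10$ and $\Xi:=m_v*\varphi(z)-h_\tau(z)$. For $t\in\{\tau,\tau+\sigma\}$ and
$f:=m_v(\cdot-z)$, Lemma~\ref{lem:BM}(ii) gives $\|G_tf\|_*\lesssim d_t(z)^{1/2}$. For fixed $M$,
this tends to $0$ with the radius of the step. By Proposition~\ref{prop:E2}(ii), applied to the
multiples of $f$,
\[
\E_t[\Xi]=h_t(z)-h_\tau(z)+o(1),\qquad
\E_t[\Xi^2]=(h_t(z)-h_\tau(z))^2+\log(\rho_t(z)/v)+c_m+o(1).
\]
By the tower property, $\E_\tau[\Delta h(z)]$ and $\E_\tau[(\Delta h(z))^2+\Delta\log\rho(z)]$ are
$o(1)$. Choosing first $M$ and then $r(\eta)$ gives the first two bounds. The third follows from the
second, since $(\Delta W)^2+\sigma\ge y^2$ and $\kappa\le4$.
\end{proof}

\begin{lemma}\label{lem:large}
In any sequence of consecutive steps, the expected number of steps of radius greater than $r$ is at
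most $C(r)$.
\end{lemma}
\begin{proof}
The points $f_\tau(4i2^{-k}y)$, $k\ge0$, are the centers of disjoint hyperbolic disks of a fixed
radius. Hence the squares of their conformal radii sum to at most $C|\Omega|$. For some bounded $k$,
Lemma~\ref{lem:step} therefore applies to the step of size $2^{-k}y$. It follows that
$\E_\tau[\sigma]\gtrsim y^2$ for every step. Now $\int_\Omega\log(\rho_t\vee cr)$ is nonincreasing
in $t$ and bounded. For small $c$, \eqref{eq:loewner} applied near the center shows that it
decreases by at least $c'r^2\sigma/y^2$ during a step of radius greater than $r$.
\end{proof}

\begin{proposition}\label{prop:E3}
Estimate \textup{(E3)} holds.
\end{proposition}
\begin{proof}
\emph{Step 1: crossings.} We map $\Omega_\tau$ to $\Hh$ by $Z_\tau$ and restart time. A curve that
crosses an avoidable quadrilateral of modulus at least $M$ hits a disk $B(u,\delta|u|)$. Here
$u\in\R\setminus\{0\}$ depends on the quadrilateral, and $\delta\to0$ as $M\to\infty$. Say $u>0$.
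Let $X_t<X'_t$ be the images of $(1\mp\sqrt\delta)u$ under the centered Loewner flow, and put
$S_t:=\log((X'_t-X_t)/X_t)$. Then $S_0\to-\infty$ as $\delta\to0$.

At the first hitting time of the disk, each semicircle around $u$ of radius between $\delta u$ and
$\sqrt\delta u$ contains an arc from its right endpoint to the left side of the curve. Thus the
extremal distance in $\Hh$ between $[X_t,X'_t]$ and $(-\infty,0]$ is at most
$2\pi/\log(1/\delta)$. For small $\delta$, this forces $S_t\ge0$.

We follow $S$ along consecutive steps of size $\eta X_t$, until it exceeds $-1$. Then
$X'_t\le2X_t$ and $|\Delta S|\le C\eta\le\frac12$. By the Loewner equation,
\[
\Delta S\le\frac{\Delta W}{X_t}+\frac{(\Delta W)^2}{2X_t^2}-\frac{3\sigma}{X_t^2}+O(\eta^3).
\]
We fix $\eta$ small. If the radius is at most $r(\eta^2)$, Lemma~\ref{lem:step} and $\kappa\le4$
give $\E_t[\Delta S]\le-\eta^2/20$. Hence $\E_t[e^{a\Delta S}]\le1$ for a small constant $a>0$. Let
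$n_t$ count the steps of larger radius. Then $e^{a(S-n)}$ is a supermartingale along the steps. By
Lemma~\ref{lem:large}, the probability that $S$ exceeds $-1$ at the end of some step is at most
$C/k+e^{a(S_0+k+1)}$, for every $k$. This is at most $\frac12$ if $k$ and then $M$ are large.

\emph{Step 2: small scales.} Fix $t$. The radius $\rho_t(f_t(4iy))$ is continuous in $W$. It tends
to $0$ with $y$, by the area bound in the proof of Lemma~\ref{lem:large}. By a diagonal argument, it
suffices to prove the convergence under $\Q_{\eps(y)}$ when this radius tends to $0$ in probability.
Consider consecutive steps of size $\eta y$ from $t$. By the distortion theorem, their radii tend to
$0$ for as long as the rescaled time and the rescaled driving function stay bounded. We let
$\eta\to0$ slowly enough with $y$ that Lemma~\ref{lem:step} applies with accuracy $\eta^2$. The
rescaled increments are then at most $\eta$. Their conditional means are $o(\E[\sigma]/y^2)$, and
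their conditional variances are $(\kappa+o(1))\E[\sigma]/y^2$, where $\E[\sigma]$ is the conditional
mean duration of the step. Since $\sigma\le\eta^2y^2$, the durations and their conditional means have
asymptotically equal sums. The martingale functional central limit theorem concludes the proof.
\end{proof}

\section{The bias of the driving function: Proof of (E4)}\label{sec:bias}
Throughout this section, $x_\kappa<x<\frac32$ and $x\ne\kappa/2$; in particular, $x>1$. We construct
two model shapes for the domain near the tip (\S\ref{ss:models}). We show that they produce a bias
(\S\ref{ss:signal}), and that the curve has many opportunities to imitate them (\S\ref{ss:count}).

\subsection{Model shapes}\label{ss:models}
Let $F_0(w):=\sqrt{w^2-4}$, which maps $\Hh$ onto $\Hh\setminus(0,2i]$. A \emph{model} is a map
$F=F_0+Q\circ F_0$, where $Q$ is holomorphic on $\Hh$ and $|Q|+|Q'|\le\frac14$. We define
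$\log F':=\log F_0'+\log(1+Q'\circ F_0)$, with the principal branches, and
\begin{equation}\label{eq:I}
I(F):=\int_\Hh\frac{\im w}{|w|^2}\,(2\im w)^{-x}\,|F'(w)|^{2-x}
\exp\Bigl(i\alpha\chi\arg F'(w)-\frac{2i\alpha}{\sqrt\kappa}\arg w\Bigr)\,dw .
\end{equation}
The integral converges absolutely: at $0$ because $x<\frac32$, and at $\infty$ because $x>1$. It is
the integral $(\rho_t^{-x}e^{i\alpha h_t},p_t)$, with $F$ in place of $f_t$.

\begin{lemma}[no cancellation]\label{lem:nondeg}
There are models $F_1,F_2$ and $c_0>0$ such that
$\max_{k=1,2}|\im(e^{i\omega'}I(F_k))|>c_0$ for every $\omega'\in\R$.
\end{lemma}
\begin{proof}
It suffices to find two models whose integrals are linearly independent over $\R$. If there are
none, then there is $\omega'$ such that $\im(e^{i\omega'}I(F))=0$ for every model. Let $H_0$ be the
integrand of $I(F_0)$, and let $a_\pm:=(2-x\pm\alpha\chi)/2$. Then
\[
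I(F)=\int_\Hh H_0\,(1+Q'\circ F_0)^{a_+}\bigl(1+\overline{Q'\circ F_0}\bigr)^{a_-}.
\]
We have $a_+>0$. Moreover, $a_-=0$ only if $\alpha=\sqrt\kappa$, that is, $x=\kappa/2$, which is
excluded. Take $Q$ vanishing at infinity with $Q'(z)=t_1(z+i)^{-k}+t_2(z+i)^{-l}$, where $k,l\ge2$
and $t_1,t_2$ are small complex numbers. Applying $\partial_{t_1}\partial_{\bar t_2}$ at $0$, we
obtain
\[
a_+a_-\int_\Hh\im(e^{i\omega'}H_0)\,(F_0+i)^{-k}\,\overline{(F_0+i)^{-l}}=0 .
\]
The function $(F_0+i)^{-1}$ is bounded, injective and nowhere zero. By the Stone--Weierstrass
theorem, $\im(e^{i\omega'}H_0)$ vanishes identically. This is false, because the argument of $H_0$
is $-\frac{2\alpha}{\sqrt\kappa}\arg w+o(1)$ at infinity.
\end{proof}

Next, we show that a small copy of a model can be drawn at the point $i$. Consider the maps $f_T$ for
Loewner evolutions in $\Hh$ itself, with all continuous driving functions and all durations $T$. Let
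$\mathcal S$ be their closure under the locally uniform convergence of $(f,\log f')$, where the
branch of $\log f_T'$ is continuous in $T$.

\begin{lemma}\label{lem:approx}
For every model $F$ and $\delta\in(0,1]$, the map $w\mapsto i+\delta F(w/\delta)$ belongs to
$\mathcal S$.
\end{lemma}
\begin{proof}
Concatenating driving functions shows that $\mathcal S$ is closed under composition. Moving the
driving function quickly gives the real translations. Keeping it constant gives the flow of the
vector field $-2/z$, and in particular the map $\delta F_0(\cdot/\delta)$. By the product formula for
flows, $\mathcal S$ contains the flow of every field $c+\sum_ka_k/(u_k-z)$ with $c,u_k\in\R$ and
$a_k>0$. By the Herglotz representation, such fields approximate every bounded holomorphic field
$\Hh\to\Hh$ locally uniformly. Hence $\mathcal S$ contains the flows of these fields too. In each
approximation, $\log f'$ converges because it is the integral of the derivative of the field along
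the flow.

Let $v:=i+\delta Q(\cdot/\delta)$ and $\Psi_t(z):=z+tv(z)$, for $t\in[0,1]$. Then
$\partial_t\Psi_t=\Psi_t'\cdot v/(1+tv')$, and $v/(1+tv')$ is bounded with positive imaginary part.
Thus $\Psi_1$ is a limit of compositions of the preceding flows. Our map is
$\Psi_1\circ\delta F_0(\cdot/\delta)$.
\end{proof}

\subsection{The bias produced by a model shape}\label{ss:signal}
Fix $K\ge1$. Lemma~\ref{lem:bias} below will provide driving functions $w_k$ on $[0,T_k]$, $k=1,2$,
and numbers $\eta,\upsilon\in(0,1)$. For $r,y>0$, $s\ge0$, $k\in\{1,2\}$ and $\varsigma=\pm1$, put
$z_0:=f_s(iy)$ and $\omega':=\omega+\alpha\chi\arg f_s'(iy)$. The \emph{signal}
$\cO(s,y,k,\varsigma)$ is the event that
\begin{enumerate}[label=\textup{(\alph*)}]
\item $r/K<\rho_s(z_0)<Kr$ and $\Theta_s(z_0)<Kr^{2-x}$;
\item $\varsigma\im(e^{i\omega'}I(F_k))>c_0$;
\item $|y^{-1}(W_{s+y^2u}-W_s)-w_k(u)|<\eta$ for all $u\in[0,T_k]$.
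\end{enumerate}
Let $t:=s+T_ky^2$. The signal is an open subset of $C[0,t]$. For $\Theta_s(z_0)$, this follows from
the Carath\'eodory continuity of $\Omega_s$ in $W$, together with Beurling's estimate, which makes
the part of the Brownian path after a close approach to the boundary negligible. Let $\Delta W(y')$
be the increment over the step of size $y'$ from $t$, and put
\[
X(s,y,k):=\frac2{(\upsilon y)^2}\int_{\upsilon y/2}^{\upsilon y}\Delta W(y')\,dy' .
\]
Then $|X|\le1$, and $\nu[X\mid\cF_t]=0$ by symmetry. At a given path, $\Delta W(y')$ is continuous in
$W$ for all but countably many $y'$. Hence $X$ is continuous in $W$.

\begin{lemma}\label{lem:bias}
One can choose $w_k,T_k,\eta,\upsilon$ and $c>0$, depending on $K$, such that
$\varsigma\,\E_t[X(s,y,k)]\ge c\,r^{2-x}$ on $\cO(s,y,k,\varsigma)$, whenever $r$ is small and
$\eps\le\eps(r)$.
\end{lemma}
\begin{proof}
We will choose a large number $M$ and then small numbers $v_0,\delta,\eta_1$, in this order, and we
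put $\upsilon:=v_0\delta$. The implicit constants below depend on none of them, nor on $K$. Let
\[
\cK:=\{M^{-1}\le|w|\le M,\ \im w\ge M^{-10}\},\qquad
\cK':=\{|w|\le1/(8\delta),\ \im w\ge\eta_1\}.
\]
Put $\hat f(w):=f_t(\delta yw)$ and $\varrho:=\delta\rho_s(z_0)/2$. By Lemma~\ref{lem:approx} and the
continuity of the Loewner equation, we can choose $w_k$ and $\eta$ so that, under (c), the map
$y^{-1}Z_s\circ\hat f$ and the logarithm of its derivative are as close as we wish on $\cK'$ to those
of $i+\delta F_k$. In particular, this map sends $\cK'$ into $B(i,\frac12)$. The distortion theorem
for $f_s$ then gives
\begin{equation}\label{eq:shape}
\rho_t(\hat f(w))\asymp\varrho\,\im w\,|F_0'(w)|\qquad(w\in\cK').
\end{equation}
For small $\delta$, it also shows that $\log f_t'(\delta yw)-\log f_s'(iy)$ is as close as we wish
to $\log F_k'(w)$ on $\cK$. Hence, by (b) and a change of variables, for large $M$,
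\begin{equation}\label{eq:main}
\varsigma\int_{\hat f(\cK)}p_t\,\rho_t^{-x}\sin(\alpha h_t+\omega)\ge
\frac{c_0}2\,\frac{\varrho^{2-x}}{\delta y},\qquad
\int_{\hat f(\cK)}p_t\,\rho_t^{-x}\lesssim\frac{\varrho^{2-x}}{\delta y}.
\end{equation}
Consider the step of size $y'=v\delta y$ from $t$, where $v\in[v_0/2,v_0]$. Its center is
$z_*=\hat f(4iv)$. By Lemma~\ref{lem:girsanov},
\[
\E_t[\Delta W]=-2\sqrt\kappa\int_{\Omega_t}D(z)\,dz,\qquad
D(z):=\E_t\Bigl[\int_t^{t+\sigma}p_u(z)\,j^\eps_u(z)\,du\Bigr].
\]

\emph{Step 1: the main term.} During the step, on $\hat f(\cK)$, the functions $\log p_u$,
$\log\rho_u$ and $h_u$ change by $O(vM)$. If $r$ is small, then $\E_t[\sigma]\ge y'^2/10$ by
Lemma~\ref{lem:step}. For $v_0$, $r$ and $\eps$ small, Proposition~\ref{prop:E2}(i) and
\eqref{eq:main} therefore give
\begin{equation}\label{eq:mainterm}
-\varsigma\int_{\hat f(\cK)}D\gtrsim y'v\,\varrho^{2-x}.
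\end{equation}

\emph{Step 2: the remainder.} Let $\mathcal A:=\Omega_t\setminus\hat f(\cK)$. We claim that
\begin{equation}\label{eq:rest}
\int_{\mathcal A}|D|\lesssim y'\,\Theta_t(z_*;\mathcal A).
\end{equation}
We use the elementary bound
$G_u(z_*,z)\ge2Y_u(z_*)Y_u(z)/|Z_u(z_*)-\overline{Z_u(z)}|^2$. If $|Z_t(z)|\ge4y'$, then $p_u(z)$
and $\rho_u(z)$ change by bounded factors during the step, so that
\[
|D(z)|\lesssim y'^2p_t(z)\,d_t(z)^{-x}\lesssim y'\,G_t(z_*,z)\,d_t(z)^{-x}.
\]
If $|Z_t(z)|<4y'$, we use that $j^\eps_u(z)$ is a martingale and that $\partial_uY_u=-2p_u$. This
gives
\[
2D(z)=Y_t(z)\,j^\eps_t(z)-\E_t\bigl[Y_{t+\sigma}(z)\,j^\eps_{t+\sigma}(z)\bigr].
\]
During the step, $|Z_u(z)|\lesssim y'$, and hence $Y_u(z)\lesssim y'G_u(z_*,z)$. Now \eqref{eq:rest}
follows from Lemma~\ref{lem:BM}(ii) at the times $t$ and $t+\sigma$, since
$\Theta_{t+\sigma}\le\Theta_t$.

\emph{Step 3: the Brownian estimate.} We run a Brownian motion in $\Hh$ from $4iv$ and map it by
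$\hat f$. It reaches modulus $u$ with probability $O(v/u)$. Until it leaves $\cK'$, we use
\eqref{eq:shape}. The function $\im w\,|F_0'(w)|$ is $O(|w|^2\wedge|w|)$, and it is
$O((\im w)^{1/2})$ when $\im w\le1$. The three parts of $\cK'\setminus\cK$ thus contribute to
$\Theta_t(z_*;\mathcal A)$ at most
\[
Cv\varrho^{2-x}\bigl(M^{2x-3}+M^{1-x}+M^{1-5(2-x)}\bigr).
\]
The rest of the path contributes at most $\Theta_t(z')$, where $z'$ is the image of the exit point
from $\cK'$. By (a) and Lemma~\ref{lem:BM}(iv),
\[
\Theta_t\le\Theta_s\lesssim Kr^{2-x}\lesssim K^2\delta^{x-2}\varrho^{2-x}
\qquad\text{on }\Omega_t\cap f_s(yB(i,\tfrac34)).
\]
An exit through the outer arc has probability $O(v\delta)$, so it contributes
$O(K^2\delta^{x-1}v\varrho^{2-x})$. After an exit through the bottom side,
$\rho_t(z')\lesssim\varrho\,\eta_1^{1/2}$. By Beurling's estimate, the motion then travels a distance
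$\varrho\,\eta_1^{1/4}$ with probability $O(\eta_1^{1/8})$. Hence
$\Theta_t(z')\lesssim K^2\delta^{x-2}\eta_1^{1/8}\varrho^{2-x}$ in this case.

Since $1<x<\frac32$, our order of choices makes $\Theta_t(z_*;\mathcal A)/(v\varrho^{2-x})$ as small
as we wish. By \eqref{eq:mainterm} and \eqref{eq:rest},
$\varsigma\E_t[\Delta W]\gtrsim y'v\varrho^{2-x}$. Averaging over $y'$ and using
$\varrho\ge\delta r/(2K)$ proves the lemma.
\end{proof}

\subsection{Counting the opportunities}\label{ss:count}
We now work under $\nu$. For parameters $a_0,K_0,C_0>0$, let $\tau_z$ be the first time $t$ at which
\begin{equation}\label{eq:good}
r\le\rho_t(z)\le er,\qquad\sin\theta_t(z)\ge a_0,\qquad Y_t(z)\ge r^{C_0},\qquad
\Theta_t(z)\le K_0r^{2-x}.
\end{equation}

\begin{lemma}\label{lem:count}
For every $\eta_2>0$, there are a compact set $\Omega'\subset\Omega$, parameters $a_0,K_0,C_0$ and
$c_1\in(0,1)$ with the following property. For all small $r$, with probability at least $1-\eta_2$,
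at least $c_1r^{-\dk}$ points $z$ of $\mathcal Z:=\Omega'\cap\frac r{100}\mathbb Z^2$ have
$\tau_z<\infty$.
\end{lemma}
\begin{proof}
By the positivity of the Minkowski content, we can choose $\Omega'$ and $c_1$ such that, with
probability at least $1-\eta_2/2$, at least $2c_1r^{-\dk}$ points of $\mathcal Z$ have
$\rho_\infty(z)<r$. Each of them spends one unit of radial time in the window
$r\le\rho_t(z)\le er$. If $\tau_z=\infty$, one of the last three conditions of \eqref{eq:good} fails
at each time of this window. By Markov's inequality, it suffices to show that the expected radial
time of failure, summed over these points, is an arbitrarily small multiple of $r^{-\dk}$.

\emph{Step 1: the angle.} By Theorem~\ref{in:size}, the expected number of points of $\mathcal Z$
that enter the window is $O(r^{-\dk})$. By the Markov property, each contributes at most
\[
\int_0^1\sup_{\sin\theta<a_0}\mathbf P_\theta(T>1-u)\,du ,
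\]
where $\mathbf P_\theta$ is the law of the diffusion started at $\theta$. This tends to $0$ with
$a_0$. We now fix $a_0$ and allow the constants to depend on it and on $\Omega'$. From now on, we
consider only times at which $\sin\theta_t(z)\ge a_0$.

\emph{Step 2: the height.} A computation gives $\mathcal L\sin^{1/2}\theta\le-c\sin^{-3/2}\theta$
for $\kappa\le4$. The derivative of $\log Y_t$ in radial time is $-1/(2\sin^2\theta_t)$. Hence
$Y_t^{-2c}\sin^{1/2}\theta_t$ is a supermartingale. The third condition thus fails at one of our
times with probability $O(r^{2cC_0})$, which is negligible if $C_0$ is large.

\emph{Step 3: the large scales.} Let $\cB_t:=((d_t\vee r)^{-x},p_t)$. By Theorem~\ref{in:size}, the
expected area of $\{z\in\Omega:d_\infty(z)\le u\}$ is $O(u^{2-\dk})$. By Lemma~\ref{lem:energy} and
Minkowski's inequality,
\begin{equation}\label{eq:Benergy}
\nu\Bigl[\int_0^\infty\cB_t^2\,dt\Bigr]\lesssim\Bigl(\sum_{u\ge r}u^{x_\kappa-x}\Bigr)^2
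\lesssim r^{2(2-x)-\dk},
\end{equation}
where we use $x>x_\kappa$. At our times, a point $w$ with $d_t(w)\ge Cr$ is at hyperbolic distance
at least $1$ from $z$. Since $\sin\theta_t(z)\ge a_0$, this gives
$G_t(z,w)\lesssim Y_t(z)p_t(w)$. By Lemma~\ref{lem:BM}(iii),
$\Theta_t(z)\lesssim r^{2-x}+Y_t(z)\cB_t$. For large $K_0$, the failure of the fourth condition
therefore implies $Y_t(z)\ge cK_0r^{2-x}/\cB_t$.

Fix $t$ and a power $y$ of $2$. The points that satisfy the first two conditions and have
$Y_t(z)\in(y/2,y]$ lie within bounded hyperbolic distance of $f_t(iy)$. Hence there are $O(1)$ of them
in $\mathcal Z$. Their radial times increase at rate $4p_t^2\lesssim y^{-2}$. The total radial time
of failure is thus at most
\[
C\int_0^\infty\sum_{y\ge cK_0r^{2-x}/\cB_t}y^{-2}\,dt\lesssim
K_0^{-2}\,r^{-2(2-x)}\int_0^\infty\cB_t^2\,dt .
\]
By \eqref{eq:Benergy}, its expectation is $O(K_0^{-2}r^{-\dk})$.
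\end{proof}

\subsection{Construction of the test}\label{ss:E4}
\begin{proof}[Proof of \textup{(E4)}]
We apply Lemma~\ref{lem:count} with $\eta_2:=\zeta[1]/2$, and we put
$n:=\lfloor c_1r^{-\dk}\rfloor$. The constants may now depend on $\zeta$.

\emph{Step 1: from opportunities to signals.} For $z\in\mathcal Z$ with $\tau_z<\infty$, let $y_z$
be the power of $2$ in $(Y/20,Y/10]$, where $Y:=Y_{\tau_z}(z)$. By \eqref{eq:good} and Beurling's
estimate, $r^{C_0}\lesssim y_z\lesssim r^{1/2}$. Let $s_z$ be the first multiple of $y_z^2$ after
$\tau_z$. With conditional probability at least $c$, the driving function moves by at most $y_z$ on
$[\tau_z,s_z]$. In this case, $z$ is at bounded hyperbolic distance from $f_{s_z}(iy_z)$, and
$\rho_{s_z}(z)\asymp r$. Hence, for a constant $K$, condition (a) holds at $(s_z,y_z)$ and
\begin{equation}\label{eq:near}
|z-f_{s_z}(iy_z)|\le Kr .
\end{equation}
We use Lemma~\ref{lem:bias} with this $K$. By Lemma~\ref{lem:nondeg}, some pair $(k,\varsigma)$
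satisfies (b). Condition (c) has a positive conditional probability that does not depend on $r$.
Call $z$ \emph{successful} if \eqref{eq:near} holds and some signal $\cO(s_z,y_z,k,\varsigma)$
occurs. Under $\nu$, this event has probability at least $c_2>0$ given $\cF_{\tau_z}$, and it is
determined by the time $\tau_z+Cr$.

\emph{Step 2: from $\nu$ to $\zeta$.} The martingale $L_t:=\nu[d\zeta/d\nu\mid\cF_t]$ is bounded by
$1$. It is almost surely uniformly continuous on $[0,\infty)$, since the filtration is Brownian. We
order the points of $\mathcal Z$ by their times $\tau_z$, breaking ties deterministically. Let $z$
be the $l$-th point, where $l\le n$, and let $\mathcal E$ be the event that it is successful. As
$r\to0$, uniformly in $l$,
\[
\zeta(\mathcal E)=\nu[L_{\tau_z+Cr}\mathbf 1_{\mathcal E}]
\ge\nu[L_{\tau_z}\mathbf 1_{\mathcal E}]-o(1)\ge c_2\,\zeta(\tau_z<\infty)-o(1)
\ge c_2\eta_2-o(1).
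\]

\emph{Step 3: the test.} For a power $y$ of $2$ and $k\in\{1,2\}$, let $N_{y,k}$ be the number of
multiples $s$ of $y^2$ for which a signal $\cO(s,y,k,\pm1)$ occurs. By \eqref{eq:near}, each signal
makes $O(1)$ points successful. Step~2 therefore gives
\[
\sum_{y,k}\zeta[N_{y,k}\wedge n]\gtrsim n,
\]
where the sum has $O(\log(1/r))$ terms. We choose $(y,k)$ with
$\zeta[N_{y,k}\wedge n]\gtrsim n/\log(1/r)$. For $l\ge1$, put $s_l:=(l-1)y^2$,
$t_l:=s_l+T_ky^2$ and $X_l:=X(s_l,y,k)$. The variable $X_l$ is $\cF_{t_{l+1}}$-measurable, since
$\upsilon<1$. Let $\varsigma_l:=\varsigma$ if $\cO(s_l,y,k,\varsigma)$ occurs and fewer than $n$
earlier signs are nonzero, and let $\varsigma_l:=0$ otherwise. This is a test of size
$N_{y,k}\wedge n\le r^{-\dk}$.

It remains to pass the bias to the limit. Let $\phi\ge0$ be a bounded continuous function of
$W|_{[0,t_l]}$ that vanishes outside $\cO(s_l,y,k,\varsigma)$. By Lemma~\ref{lem:bias},
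$\mu_\eps[(\varsigma X_l-cr^{2-x})\phi]\ge0$ for all small $\eps$. Since $X_l$ is bounded and
continuous, the same inequality holds for $\mu$. The signal is open, so its indicator is an
increasing limit of such functions $\phi$, and it follows that
$\varsigma\,\mu[X_l\mid\cF_{t_l}]\ge cr^{2-x}$ on the signal.
\end{proof}

All four estimates are now established, and the proof of Theorem~\ref{thm:main} is complete.

\end{document}
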